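\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\He}{\mathrm{He}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\cL}{\mathcal{L}}

\title{Computation-information gap in learning\\ arbitrary mixtures of isotropic Gaussians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how accurately a mixture of $K$ isotropic Gaussians in $\R^p$ can be learned in polynomial time from $n$ observations, with no assumption on its centers or its weights. Without computational constraints, the squared Hellinger risk is of order $Kp/n$, up to a logarithm. For $p\geq K$, we identify the polynomial-time rate as $K\sqrt{(p+K^2)/n}$, up to an arbitrarily small power of $n$. We do so by (i) constructing a polynomial-time estimator that attains this rate for every mixture, and (ii) proving a matching low-degree polynomial lower bound. Accuracy $\eps$ thus costs $(pK^2+K^4)/\eps^2$ observations instead of $Kp/\eps$. For $p<K$, our estimator needs $pK^3/\eps^2$ observations, which matches the lower bound when $K$ is an integer power of $p$. With the same number of observations as for constant accuracy, the algorithm perfectly clusters any balanced mixture whose squared separation is a large enough multiple of $\log n$.
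\end{abstract}

\section{Introduction}

How many observations does an efficient algorithm need in order to learn a mixture of isotropic Gaussians? Even, Giraud and Verzelen \cite{EGV24} gave evidence that, for clustering a balanced and separated mixture in high dimension, it needs many more than an unconstrained procedure. This paper determines the size of the gap for the problem of learning an arbitrary mixture.

\paragraph{Set-up.}
Let $\phi$ be the standard Gaussian density. The observations $Y_1,\ldots,Y_n\in\R^p$ are i.i.d.\ with density
\[
f=\sum_{c=1}^K w_c\,\phi(\cdot-\mu_c),\qquad w_c\geq0,\quad \sum_c w_c=1,\quad \mu_c\in\R^p .
\]
We write $\mathcal M_{K,p}$ for the set of all such densities. The centers may be arbitrarily close or arbitrarily far apart, and the weights may be arbitrarily small. An estimator is a non-negative function $\hat f$, and its loss is
\[
h^2(f,\hat f)=\int\Big(\sqrt f-\sqrt{\hat f}\Big)^2 .
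\]
It is \emph{polynomial-time} if it can be built, and evaluated at any point, with polynomially many operations on real numbers, Gaussian draws and spectral decompositions.

\paragraph{Known barriers.}
The minimax risk over $\mathcal M_{K,p}$ is of order $Kp/n$ up to a logarithm, see \cite{Lecestre} for the upper bound. The minimax estimators are not efficient, and the results on clustering suggest that this is unavoidable. Let $\Delta^2=\min_{c\neq c'}\|\mu_c-\mu_{c'}\|^2/2$ and consider equal weights. Up to logarithms, low-degree polynomials fail to cluster when $\Delta^2\leq\sqrt{pK^2/n}\wedge\sqrt p$ \cite{EGV24,EGV25}. For $p\geq K$, Carpentier and Verzelen \cite{CV1} found a second barrier at $\Delta^2\leq (K/n^{1/4})\wedge\sqrt K$. At a polylogarithmic separation, these barriers require
\begin{equation}\label{eq:barrier}
n\gtrsim pK^2+K^4 .
\end{equation}
For $p<K$, they conjecture in \cite{CV2} that $n\geq pK^3$ suffices for every configuration of centers at a subpolynomial separation. The matching procedures of \cite{CV1,CV2} are analysed for specific random centers.

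On the algorithmic side, it was shown only recently, by Do and Dao \cite{DD}, that the whole class $\mathcal M_{K,p}$ can be learned in polynomial time. Their sample size is a polynomial in $p$, $K$ and the inverse accuracy, which is not matched with a lower bound. Two questions remain.
\begin{enumerate}
\item Is the sample size \eqref{eq:barrier} enough to learn \emph{every} mixture in polynomial time? Overlapping components, small weights and moments of higher order could all create further barriers.
\item How fast can the risk of a polynomial-time estimator decrease with $n$?
\end{enumerate}

\paragraph{Our contribution.}
Both answers are expressed through the quantity
\begin{equation}\label{eq:xi}
\xi=\sqrt{\frac{p+K\,(p\wedge K)}{n}}\ ,
\end{equation}
which plays the role of the smallest weight at which a component can be found efficiently.
\begin{enumerate}
\item For every $\delta>0$, we build a polynomial-time estimator whose risk is $O(n^\delta K\xi)$, uniformly over $\mathcal M_{K,p}$ and for all $n,p,K$ (Theorem~\ref{thm:upper}). So there is no further barrier. This is our main result, and it is unconditional.
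\item We prove a non-asymptotic low-degree lower bound (Theorem~\ref{thm:lower}). It indicates that the rate $K\xi$ cannot be improved in polynomial time when $p\geq K$, or when $K$ is an integer power of $p$.
\end{enumerate}

\begin{center}
\begin{tabular}{c|c|c}
$\vphantom{\Bigg|}\displaystyle n\ll\frac{Kp}{\eps}$ &
$\displaystyle \frac{Kp}{\eps}\ll n\ll\frac{pK^2+K^4}{\eps^2}$ &
$\displaystyle n\gg\frac{pK^2+K^4}{\eps^2}$\\\hline
\vphantom{\bigg|}Impossible & Hard (low-degree evidence) & Easy
\end{tabular}

\medskip
\textit{Reaching $h^2\leq\eps$ over $\mathcal M_{K,p}$ when $p\geq K$. The signs $\ll$, $\gg$ hide arbitrarily small powers of $n$.}
\end{center}

The main difficulty is that overlapping components call for moments of order $\log n$. Estimating them inflates the variance by a power of $n$, which changes the exponent of the sample size. We only use moments of order $\kappa\log n$, with $\kappa$ an arbitrarily small constant, and we make up for the missing orders with a random search. This search costs time but no observations.

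\paragraph{Literature review.}
Liu and Li \cite{LL} cluster at separation $\Delta^2\geq\log^{1+c}K$ by projecting tensors, one factor at a time, on subspaces of dimension $K$. Diakonikolas and Kane \cite{DK24} developed this method and learned mixtures whose centers lie in a ball of radius $O(\sqrt{\log K})$. Earlier, they obtained a quasi-polynomial algorithm for all mixtures, by covering the points whose tensor power lies near a small subspace \cite{DK20}. Our algorithm builds on both ideas. Like \cite{DD}, it also splits each observation into independent views and expands the density around anchor points. For fixed $K$ and bounded centers, the minimax rate $p/n$ of \cite{DWYZ} is attained in polynomial time \cite{HC}.

We borrow four other tools: spectral filtering from robust statistics \cite{DKKLMS}, contraction with lucky Gaussian vectors from tensor decomposition \cite{BKS,MSS}, greedy likelihood maximization \cite{LB}, and densities written as positive semidefinite quadratic forms \cite{RC}. Such densities are also fitted to Gaussian mixtures in \cite{PSD}.

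Low-degree lower bounds for estimation originate in \cite{SW}, and our proof uses a dual certificate as in \cite{SohnWein}. The idea that low-order moments are masked by the randomness of the centers, and high-order moments by the noise, is due to \cite{CV2}, where the weights are equal. The dependence on $\eps$ requires small weights, and we implement this idea through a short inversion argument that allows them.

\paragraph{Outline and notation.}
Section~\ref{sec:lower} contains the lower bound, Section~\ref{sec:upper} the upper bound, and Section~\ref{sec:discussion} a discussion. The two theorems are proved in Appendices~\ref{app:lower} and~\ref{app:upper}. We write $\|\cdot\|$ for the Euclidean norm of a vector or a tensor and for the operator norm of a matrix, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_r$ for the $L^r$ norm of a random variable.

\section{Low degree polynomial lower bound}\label{sec:lower}

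A polynomial does not output a density, so we consider a simpler task that any good density estimator solves. The task is to decide whether a new point belongs to a large central cluster or to one of many small ones.

\begin{definition}\label{def:prior}
Let $d\leq p$ and $k\geq1$ be integers, let $0<w\leq 1/(2k)$ and $\bar\Delta>0$, and set $\lambda=\bar\Delta/\sqrt d$. Draw $u_1,\ldots,u_k$ independently and uniformly in $\{-1,1\}^d$, viewed as a subset of $\R^p$. Given them, draw $Y=(Y_1,\ldots,Y_n)$ i.i.d.\ from
\[
f=(1-kw)\phi+w\sum_{c=1}^kf_c,\qquad f_c=\tfrac12\phi(\cdot-\lambda u_c)+\tfrac12\phi(\cdot+\lambda u_c).
\]
An additional point $Y_0$ is drawn from $f_1$ under $\P$, and from $\phi$ under $\Q$.
\end{definition}

\begin{prop}\label{prop:test}
Assume that $K\geq2k+1$ and $\bar\Delta^2\geq8\log(8/w)$. If the risk of $\hat f$ is at most $r\leq1$ on $\mathcal M_{K,p}$, then the two error probabilities of the test $\1\{\hat f(Y_0)\geq e^{\bar\Delta^2/4}\phi(Y_0)\}$ add up to at most $4r/(kw)+5e^{-\bar\Delta^2/128}$.
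\end{prop}
\begin{proof}
We have $\E\int\hat f\leq2+2r\leq4$, so the error under $\Q$ is at most $4e^{-\bar\Delta^2/4}$ by Markov's inequality. The set $S=\{\hat f<f/4\}$ satisfies $\int_Sf\leq4h^2(f,\hat f)$. Since the $u_c$ are exchangeable,
\[
\P(Y_0\in S)=\frac1k\sum_c\E\int_Sf_c\leq\frac{4r}{kw}.
\]
Under $\P$, we have $f(Y_0)/\phi(Y_0)\geq(w/2)e^{\bar\Delta^2/2+\bar\Delta G}$ for a standard normal variable $G$. This is at least $4e^{\bar\Delta^2/4}$ unless $G<-\bar\Delta/8$.
\end{proof}

The power of polynomials of degree $D$ for this test is measured by
\[
\Adv_{\leq D}=\sup_{\deg F\leq D}\frac{\E_\P[F(Y_0,Y)]}{\sqrt{\E_\Q[F(Y_0,Y)^2]}}\ .
\]
Constants achieve the value $1$. A bound $\Adv_{\leq D}=1+o(1)$ for polylogarithmic $D$ is the usual low-degree evidence that no polynomial-time test succeeds \cite{KWB}.

\begin{thm}\label{thm:lower}
There is a numerical constant $C$ such that the following holds. Let $m\geq0$ and $D\geq2m+2$ be integers, and assume that $8D\bar\Delta^2\leq\sqrt d$ and
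\[
\zeta:=CD^2\left[\1_{m\geq1}\frac{(16D^2d)^m}{k}+nw^2\Big(\frac{16D^2\bar\Delta^4}{d}\Big)^{m+1}\right]<1 .
\]
Then, under the prior of Definition~\ref{def:prior}, we have $\Adv^2_{\leq D}\leq e^{\bar\Delta^4/(2d)}/(1-\zeta)$.
\end{thm}

To read off a rate, let $n\to\infty$ with $3\leq K\leq n$ and $p\geq n^a$ for some fixed $a>0$. Take $D$ polylogarithmic in $n$, $\bar\Delta=\log n$ and $k=\lfloor(K-1)/2\rfloor$. Choose
\begin{itemize}
\item $m=0$ and $d=p$, if $p\geq K^2$;
\item $m=1$ and $d=k/\mathrm{polylog}(n)$, if $K\leq p<K^2$;
\item $d=p/\mathrm{polylog}(n)$, if $K=p^m$ for a fixed integer $m\geq 2$.
\end{itemize}
In each case, $\sqrt{d^{m+1}/n}$ equals $\xi$ up to a polylogarithmic factor. Theorem~\ref{thm:lower} therefore gives $\Adv_{\leq D}=1+o(1)$ for $w=(2k)^{-1}\wedge(\xi/\mathrm{polylog}(n))$. By Proposition~\ref{prop:test}, an estimator with risk
\[
r\leq\frac{1\wedge K\xi}{\mathrm{polylog}(n)}
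\]
would solve, with vanishing error, a testing problem on which all polynomials of degree $D$ fail.

\paragraph{Sketch of the proof.}
For each monomial of $u_1$, we build a random variable of small variance that has the same correlations with all the polynomials of degree $D$ in $Y$. These correlations are, formally, the moments of a Gibbs measure on $\{-1,1\}^d$. The couplings of order larger than $2m$ can be imitated cheaply by the noise of the central cluster. The couplings of lower order cannot, but the \emph{moments} of lower order can be imitated by the $k$ centers. We therefore reparametrize the Gibbs measure by its low-order moments and its high-order couplings. The coefficients of this change of variables are bounded independently of $d$, which reduces the problem to a moment computation for independent signs.

\section{Polynomial-time upper bound}\label{sec:upper}

\subsection{Learning every mixture at the computational barrier}

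\begin{thm}\label{thm:upper}
For every $\delta\in(0,1)$, there are a constant $C_\delta$ and a randomized estimator $\hat f$, which can be built and evaluated in time $(2npK)^{C_\delta}$, such that for all $n,p,K\geq1$,
\[
\sup_{f\in\mathcal M_{K,p}}\E\big[h^2(f,\hat f)\big]\leq C_\delta\,n^\delta\,K\sqrt{\frac{p+K(p\wedge K)}{n}}\ .
\]
\end{thm}

\paragraph{Sketch of the proof.}
A spectral step reduces the dimension to $d=p\wedge K$. Three steps follow.

First, fix an anchor $a$ and a radius $R$, and let $x_c=(\mu_c-a)/R$. For $t\leq\kappa\log n$, we estimate a subspace of dimension $K$ that nearly contains $x_c^{\otimes t}$ whenever $\|x_c\|\leq1$ (Lemma~\ref{lem:tower}). Going from $t-1$ to $t$ is a spectral problem in dimension $Kd$, whose noise level $\sqrt{Kd/n}$ is the second term of \eqref{eq:xi}. Distant components could increase this noise without bound, and a filter removes their effect.

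Second, a random search turns such a subspace into a polynomial list of points, one of which is close to $x_c$ (Lemma~\ref{lem:list}). Alternating the two steps halves the radius at each round. We end with a list that approximates every center of weight $w_c\gg\xi$ within a \emph{small} multiple of $\sqrt{\log n}$.

Third, around so close an anchor, the square root of a component is well approximated by a polynomial of degree $\kappa\log n$ whose coefficients lie in the estimated subspaces (Lemma~\ref{lem:approx}). We fit a mixture of squares of such polynomials by a greedy convex procedure (Lemma~\ref{lem:fit}).

\subsection{Clustering}

\begin{cor}\label{cor:clustering}
For every $\delta\in(0,1)$, there are a constant $C_\delta$ and a polynomial-time algorithm with the following property. If $n\geq C_\delta$, $\min_cw_c\geq n^\delta\xi$ and $\Delta^2\geq C_\delta\log n$, then the algorithm recovers exactly the partition of $Y_1,\ldots,Y_n$ into components, with probability at least $1-n^{-2}$.
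\end{cor}

For weights of order $1/K$, the condition reads $n^{1-2\delta}\gtrsim pK^2+K^3(p\wedge K)$. Up to the factor $n^{2\delta}$, this matches \eqref{eq:barrier} for arbitrary centers, and it confirms the conjectured sample size $pK^3$ of \cite{CV2}. A separation $\Delta^2\gtrsim\log n$ is necessary for exact recovery, even without computational constraints \cite{EGV24}.

\section{Discussion}\label{sec:discussion}

\subsection{Comparing the statistical and computational rates}
At constant accuracy and for $p\geq K$, efficiency multiplies the sample size by $K+K^3/p$. The gap widens as the accuracy improves, since the computational rate decreases as $n^{-1/2}$ and the statistical rate as $n^{-1}$. Both effects have the same cause. A separated component can be found by exhaustive search once its weight exceeds about $p/n$, whereas efficient methods need weight $\xi$, and they may miss about $K$ components of that weight. In particular, a polynomial gap already appears for $K=3$. This is consistent with \cite{HC}, because the norms of the centers in the lower bound grow with $n$.

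\subsection{Limitations}
Theorem~\ref{thm:lower} is evidence of hardness, and not a proof against all polynomial-time algorithms: the low-degree heuristic has counterexamples \cite{BHJK}. When $p<K$ and $K$ is far from an integer power of $p$, our two bounds do not match.

The estimator is not itself a Gaussian mixture, and it is not normalized, although normalizing it would at most double $h$. It uses $K$ and the noise variance, and the exponent of its running time grows very quickly as $\delta\to0$. Finally, the rate is matched in Hellinger loss. For $p\geq K$ and total variation error $\eps$, our bounds place the sample size between $(pK^2+K^4)/\eps^2$ and $(pK^2+K^4)/\eps^4$. They settle its dependence on $p$ and $K$, but not on $\eps$.

\appendix

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

Write $Y_i=X_i+Z_i$, where $X_i$ is the center of the $i$-th observation and $Z_i$ its noise. In this appendix, $A$ and $B$ are subsets of $[d]$ of \emph{even} cardinality, and $u^A$ is the product of the coordinates of $u$ indexed by $A$. We call $A$ \emph{low} if $0<|A|\leq2m$, and \emph{high} if $2m<|A|\leq D$.

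The Hermite polynomials satisfy $\E\,\He_\beta(x+Z)=x^\beta$ and $\E[\He_\beta(Z)\He_{\beta'}(Z)]=\beta!\,\1_{\beta=\beta'}$. Let $\mathcal B(A)$ be the set of the $\beta\in\N^p$, supported in $[d]$, whose odd entries are exactly those indexed by $A$. Then
\begin{equation}\label{eq:sinh}
\sum_{\beta\in\mathcal B(A)}\frac{\lambda^{2|\beta|}}{\beta!}=\sinh(\lambda^2)^{|A|}\cosh(\lambda^2)^{d-|A|}\leq e^{\bar\Delta^4/(2d)}\lambda^{2|A|}\leq2\lambda^{2|A|}.
\end{equation}

\subsection{Reduction to certificates}

For a square-integrable variable $V$, let $\widehat V(\alpha)=\E[V\He_\alpha(Y)]$, where $\alpha\in\N^{n\times p}$ and $|\alpha|\leq D$. Suppose that for each $B$ we have a variable $V_B$ with $\widehat{V_B}=\widehat{u_1^B}$. Expand a polynomial of degree at most $D$ as $F=\sum_\beta F_\beta(Y)\He_\beta(Y_0)/\sqrt{\beta!}$. Then $\E_\Q F^2=\sum_\beta\|F_\beta\|_2^2$, and
\[
\E_\P F=\sum_B\sum_{\beta\in\mathcal B(B)}\frac{\lambda^{|\beta|}}{\sqrt{\beta!}}\,\E[F_\beta u_1^B]
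=\sum_B\sum_{\beta\in\mathcal B(B)}\frac{\lambda^{|\beta|}}{\sqrt{\beta!}}\,\E[F_\beta V_B].
\]
The Cauchy--Schwarz inequality and \eqref{eq:sinh} give
\begin{equation}\label{eq:dual}
\Adv_{\leq D}^2\leq e^{\bar\Delta^4/(2d)}\sum_B\lambda^{2|B|}\|V_B\|_2^2 .
\end{equation}

We compute the vectors $\widehat V$ in the following algebra $\mathcal A$. Its elements are the real functions on $\{\alpha:|\alpha|\leq D\}$, and its product is
\[
(ab)(\alpha)=\sum_{I}a(\alpha_I)\,b(\alpha-\alpha_I).
\]
Here $I$ ranges over the subsets of the non-zero rows of $\alpha$, and $\alpha_I$ keeps only the rows in $I$. This algebra is commutative and associative, with unit $\1_{\alpha=0}$. A product of more than $D$ elements that vanish at $\alpha=0$ is zero, so all the power series below are finite sums.

Define $t_A\in\mathcal A$ by $t_A(\alpha)=w\lambda^{|\alpha|}$ if $\alpha$ has exactly one non-zero row and this row lies in $\mathcal B(A)$, and by $t_A(\alpha)=0$ otherwise. Note that $t_A=0$ if $|A|>D$. Set $\tau(u)=\sum_At_Au^A$. The rows of $Y$ are independent given the centers, so
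\begin{equation}\label{eq:exp}
\E[\He_\alpha(Y)\mid u_1,\ldots,u_k]=\prod_{i:\,\alpha_i\neq0}\ \sum_{c=1}^k\tau(u_c)(\alpha_{\{i\}})=\Big(\prod_{c=1}^ke^{\tau(u_c)}\Big)(\alpha).
\end{equation}
Let $\E_u$ be the average over $u\in\{-1,1\}^d$. Put $M=\E_ue^{\tau(u)}$, which is invertible because $M(0)=1$, and
\[
\rho_B=M^{-1}\,\E_u\big[u^Be^{\tau(u)}\big].
\]
By \eqref{eq:exp}, we have $\widehat{u_1^B}=M^k\rho_B$. The new coordinates, and their costs, are
\[
(z_A,\sigma_A^2)=\begin{cases}(\rho_A,\ 2/k)&\text{if $A$ is low,}\\ (t_A,\ 4nw^2\lambda^{2|A|})&\text{if $A$ is high.}\end{cases}
\]
Below, $\mathbf A=(A_1,\ldots,A_j)$ is a tuple of low or high sets with $0\leq j\leq D$. We write $z_{\mathbf A}=\prod_lz_{A_l}$ and $\sigma^2_{\mathbf A}=\prod_l\sigma^2_{A_l}$, and $\partial\mathbf A$ is the symmetric difference of the $A_l$.

\begin{lem}\label{lem:blocks}
There are variables $V_{\mathbf A}$ such that $\widehat{V_{\mathbf A}}=M^kz_{\mathbf A}$ and $\|V_{\mathbf A}\|_2^2\leq j!\,\sigma^2_{\mathbf A}$. Moreover, $V_{\mathbf A}$ and $V_{\mathbf A'}$ are orthogonal unless $\mathbf A'$ is a reordering of $\mathbf A$.
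\end{lem}

\begin{lem}\label{lem:inversion}
There are a numerical constant $C_0$ and real numbers $|\kappa_{\mathbf A}|\leq C_0^j$ such that, for every $B$,
\[
\rho_B=\sum_{\mathbf A:\ \partial\mathbf A=B}\kappa_{\mathbf A}z_{\mathbf A}.
\]
\end{lem}

By these lemmas, we may take $V_B=\sum_{\partial\mathbf A=B}\kappa_{\mathbf A}V_{\mathbf A}$ in \eqref{eq:dual}. A tuple has at most $j!$ reorderings, so
\[
\|V_B\|_2^2\leq\sum_{\partial\mathbf A=B}(j!)^2C_0^{2j}\sigma^2_{\mathbf A}.
\]
Let $s\in\{-1,1\}^d$ have independent coordinates of mean $\lambda^2$, and let $\Omega=\sum_A\sigma_A^2s^A$, the sum being over low and high sets. Since $\lambda^{2|\partial\mathbf A|}=\E\prod_ls^{A_l}$, we obtain
\begin{equation}\label{eq:overlap}
\sum_B\lambda^{2|B|}\|V_B\|_2^2\leq\sum_{j=0}^D(j!)^2C_0^{2j}\,\E[\Omega^j]\leq\sum_{j=0}^D\big(C_0^2D^2\|\Omega\|_D\big)^j .
\end{equation}

It remains to bound $\|\Omega\|_D$. Let $S=\sum_as_a$. The sum $e_\ell=\sum_{|A|=\ell}s^A$ is the coefficient of $x^\ell$ in $\prod_a(1+xs_a)$. On the complex circle $|x|=r$, this product has modulus at most $e^{r|S|+dr^2/2}$. Cauchy's estimate with $r=(|S|+\sqrt d)^{-1}$ gives $|e_\ell|\leq e\,(|S|+\sqrt d)^\ell$. We have $\E S=\bar\Delta^2\leq\sqrt d$, and $\|S-\E S\|_{D^2}\leq2D\sqrt d$ by symmetrization and Khintchine's inequality. Hence $\|e_\ell\|_D\leq e\,(4D\sqrt d)^\ell$ for $\ell\leq D$, and
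\[
\|\Omega\|_D\leq\frac{2e}{k}\sum_{l=1}^m(16D^2d)^l+4e\,nw^2\sum_{l>m}\Big(\frac{16D^2\bar\Delta^4}{d}\Big)^l .
\]
Each geometric sum is at most twice its largest term. Thus $C_0^2D^2\|\Omega\|_D\leq\zeta$ when $C$ is large enough, and the theorem follows from \eqref{eq:dual} and \eqref{eq:overlap}.

\subsection{Proof of Lemma~\ref{lem:blocks}}

For a high set $A$ and $i\in[n]$, let
\[
\chi_{i,A}=\frac{\1_{X_i=0}}{1-kw}\sum_{\beta\in\mathcal B(A)}\frac{w\lambda^{|\beta|}}{\beta!}\He_\beta(Z_i).
\]
These variables are centered and independent of the centers. They are independent for distinct $i$, and orthogonal for distinct $A$. By \eqref{eq:sinh}, $\E\chi_{i,A}^2\leq4w^2\lambda^{2|A|}$. Furthermore,
\begin{equation}\label{eq:chi}
\E[\chi_{i,A}\He_\beta(Y_i)\mid u_1,\ldots,u_k]=w\lambda^{|\beta|}\1_{\beta\in\mathcal B(A)} .
\end{equation}

Reorder $\mathbf A$ so that $A_1,\ldots,A_r$ are low and the other sets are high. If $r\geq1$, then $m\geq1$, and $\zeta<1$ implies $k\geq2D$. Hence $(k)_r:=k(k-1)\cdots(k-r+1)\geq(k/2)^r$. Define
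\[
V_{\mathbf A}=\Bigg(\frac1{(k)_r}\sum_{\substack{c_1,\ldots,c_r\\\text{distinct}}}\ \prod_{l\leq r}u_{c_l}^{A_l}\Bigg)\Bigg(\sum_{\substack{i_{r+1},\ldots,i_j\\\text{distinct}}}\ \prod_{l>r}\chi_{i_l,A_l}\Bigg).
\]
By \eqref{eq:exp} and \eqref{eq:chi}, the conditional expectation of the second factor times $\He_\alpha(Y)$, given the centers, is the value at $\alpha$ of $\prod_{l>r}t_{A_l}\prod_ce^{\tau(u_c)}$. Multiplying by the first factor and averaging over the independent centers gives $\widehat{V_{\mathbf A}}=M^kz_{\mathbf A}$.

The two factors are independent. In each of them, two monomials are orthogonal unless they attach the same sets to the same indices. This proves the orthogonality claim. It also bounds the second moments of the two factors by $r!/(k)_r$ and $(j-r)!\prod_{l>r}\big(n\,\E\chi_{1,A_l}^2\big)$, which gives the bound on the norm.

\subsection{Proof of Lemma~\ref{lem:inversion}}

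Consider the following functions from $\{-1,1\}^d$ to $\mathcal A$:
\[
\theta=\tau-t_\emptyset,\qquad\rho=\sum_B\rho_Bu^B,\qquad z=\sum_{A\text{ low or high}}z_Au^A .
\]
Since $\E_u\theta=0$, we have
\[
\rho=\frac{e^\theta}{\E_ue^\theta}=e^\theta\sum_{l\geq0}\big(-\E_u[e^\theta-1-\theta]\big)^l=:1+\theta+\mathcal R(\theta).
\]
The remainder $\mathcal R(\theta)$ is a linear combination of expressions formed from at least two copies of $\theta$ by taking products and applying $\E_u$. The absolute values of the coefficients of the expressions with $j$ copies add up to at most the coefficient of $y^j$ in
\[
\widetilde{\mathcal R}(y)=\frac{e^y}{1-(e^y-1-y)}-1-y=O(y^2).
\]

Let $\Pi$ be the projection on the characters $u^A$ with $A$ low. By definition, $z=\Pi\rho+\theta-\Pi\theta$, that is,
\[
\theta=z-\Pi\mathcal R(\theta).
\]
We substitute this identity into itself repeatedly. The process terminates, because the values of $\theta$ and $z$ vanish at $\alpha=0$. It writes $\rho$ as a linear combination of expressions formed from $j\leq D$ copies of $z$ by taking products and applying $\E_u$ and $\Pi$. For each $j$, the absolute values of the coefficients add up to at most the coefficient of $x^j$ in $1+\Theta+\widetilde{\mathcal R}(\Theta)$, where the series $\Theta(x)$ solves $\Theta=x+\widetilde{\mathcal R}(\Theta)$ with $\Theta(0)=0$. By the implicit function theorem, $\Theta$ is analytic near $0$, so this coefficient is at most $C_0^j$.

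Finally, expand each expression by multilinearity. When its $j$ arguments are $u^{A_1},\ldots,u^{A_j}$, its value is either $0$ or $u^{\partial\mathbf A}$, since $\E_u$ and $\Pi$ either fix or kill a character. Taking the coefficient of $u^B$ proves the lemma.

\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

Set $d=p\wedge K$ and $\gamma=\delta/5$. Constants may depend on $\delta$, and $C$ may change from line to line. We may assume that $n$ is larger than a constant and that $n^\delta K\xi\leq1$, since otherwise $\hat f=\phi$ satisfies the bound. Then
\begin{equation}\label{eq:standing}
p\leq n^{1-2\delta},\qquad(Kd)^2\leq K^3d\leq n^{1-2\delta}.
\end{equation}
We split the sample into batches of size $N=\lfloor n/\log^3n\rfloor$. The algorithm uses $O(\log^2n)$ of them, and each step is analysed conditionally on the preceding ones. A component is called \emph{heavy} if $w_c\geq n^{4\gamma}\xi$. Since $\xi\geq n^{-1/2}$, a given batch contains at least $Nw_c/2$ points of every heavy component, with probability at least $1-n^{-10}$.

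We use three standard facts.
\begin{itemize}
\item[(F1)] A polynomial $F$ of degree at most $T$ in Gaussian variables satisfies $\|F\|_r\leq(r-1)^{T/2}\|F\|_2$ for $r\geq2$ \cite{Janson}.
\item[(F2)] Let $S$ be a random matrix of size at most $n\times n$ with $\|S\|\leq b$, $\|\E SS^T\|\leq v$ and $\|\E S^TS\|\leq v$. With probability at least $1-n^{-10}$, the mean of $N$ independent copies of $S$ is within $C(\sqrt{v\log(n)/N}+b\log(n)/N)$ of $\E S$ in operator norm \cite{Tropp}.
\item[(F3)] For $a\geq b$, the singular values of an $a\times b$ standard Gaussian matrix are all within $\sqrt b+s$ of $\sqrt a$, with probability at least $1-2e^{-s^2/2}$ \cite{DS}.
\end{itemize}

\subsection{Dimension reduction}\label{sec:pca}

If $p\leq K$, set $P=I$. Otherwise, stack a batch into a matrix $\mathbf Y=\mathbf X+\mathbf Z\in\R^{N\times p}$, signal plus noise, and let $P$ be the projector on its $K$ leading right singular vectors. Let $\Pi_{\mathbf X}$ be the projector on the column space of $\mathbf X$, whose dimension is at most $K$. For a unit vector $v$,
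\[
2|\langle\mathbf Xv,\mathbf Zv\rangle|\leq\tfrac12\|\mathbf Xv\|^2+2\|\Pi_{\mathbf X}\mathbf Z\|^2 .
\]
By (F3) and \eqref{eq:standing}, with probability at least $1-n^{-10}$ and for $b=C\sqrt{Np\log n}$,
\[
\tfrac12\mathbf X^T\mathbf X-bI\preceq\mathbf Y^T\mathbf Y-NI\preceq\tfrac32\mathbf X^T\mathbf X+bI .
\]
The $(K+1)$-th eigenvalue of the middle matrix is thus at most $b$. Hence $\|\mathbf Xv\|^2\leq4b$ for every unit vector $v$ with $Pv=0$, and every heavy component satisfies
\begin{equation}\label{eq:pca}
\|\mu_c-P\mu_c\|^2\leq\frac{8b}{Nw_c}\leq\frac{n^\gamma\xi}{w_c}.
\end{equation}
The loss $h^2$ is jointly convex, and between two components it is at most $2\wedge(\|\mu-\mu'\|^2/4)$. So the mixture with centers $P\mu_c$ is within $2Kn^{4\gamma}\xi$ of $f$ in $h^2$.

We project the remaining batches on the range of $P$, identified with $\R^d$. Until Section~\ref{sec:end}, $\mu_c$ denotes the projected center.

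\subsection{Subspaces containing the tensor powers}

A \emph{tower} of height $T$ is a sequence of matrices $Q_t\in\R^{k_t\times k_{t-1}d}$, $1\leq t\leq T$, with orthonormal rows, where $k_0=1$ and $k_t\leq K$. It defines
\[
U_0=1,\qquad U_t=Q_t(U_{t-1}\otimes I_d).
\]
The rows of $U_t$ are an orthonormal basis of a subspace $W_t\subset(\R^d)^{\otimes t}$. We never store $U_t$. The recursion computes $U_t(y_1\otimes\cdots\otimes y_t)$ in polynomial time.

\begin{lem}\label{lem:tower}
There is a constant $\kappa_0\in(0,1)$ such that the following holds. Let $a\in\R^d$, $1\leq T\leq\kappa_0\log n$ and $R\geq\sqrt{2T}$, and set $x_c=(\mu_c-a)/R$. From $O(\log n)$ batches, one can compute in polynomial time a tower of height $T$ such that, with probability at least $1-n^{-5}$,
\[
\dist(x_c^{\otimes t},W_t)^2\leq n^{3\gamma}\xi/w_c\qquad\text{for all $t\leq T$ and all $c$ with $\|x_c\|\leq1$.}
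\]
\end{lem}

\begin{proof}
Call $c$ \emph{near} if $\|x_c\|\leq1$. Given an observation $Y$, draw standard Gaussian vectors $g_1,\ldots,g_{2T}$, with average $\bar g$, and set
\[
y_s=\big(Y-a+\sqrt{2T}(g_s-\bar g)\big)/R .
\]
Given the label $c$ of $Y$, the $y_s$ are independent with law $\mathcal N(x_c,(2T/R^2)I)$. Assume that $U_{t-1}$ has been built. Define
\[
\psi=U_{t-1}(y_1\otimes\cdots\otimes y_{t-1})\otimes y_t,
\]
and define $\psi'$ in the same way from $y_{T+1},\ldots,y_{T+t}$. These vectors have dimension at most $Kd$. Given $c$, they are i.i.d.\ with mean $\nu_c=U_{t-1}x_c^{\otimes(t-1)}\otimes x_c$.

\medskip\noindent\emph{Tails of the near components.}
If $c$ is near, then $\E[y_sy_s^T\mid c]\preceq2I$, so $\E[\psi\psi^T\mid c]\preceq2^TI$. Let $q=\lceil20/\gamma\rceil$, $\kappa_0=\gamma/(2\log(4q))$ and $B=n^\gamma$. For an orthogonal projector $\Pi$ of rank $r$, (F1) and Minkowski's inequality bound the conditional $L^q$ norm of $\|\Pi\psi\|^2$ by $r(4q)^T\leq rn^{\gamma/2}$. Hence
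\begin{equation}\label{eq:tail}
\P\big(\|\Pi\psi\|^2>Br\mid c\big)\leq n^{-10}.
\end{equation}

\noindent\emph{The filter.}
Let $J=\lceil1/\gamma\rceil$, $b_j=6^jB^2$ and $\Pi_0=I$. We construct projectors $\Pi_j$, with ranks $r_j$, as follows. For $j=0,\ldots,J$, set
\[
\omega_j(\psi)=\prod_{l\leq j}\1\{\|\Pi_l\psi\|^2\leq Br_l\},\qquad\Sigma_j=\E[\omega_j(\psi)\psi\psi^T],
\]
where the expectation is under the whole mixture. Let $\widehat\Sigma_j$ be the empirical version of $\Sigma_j$ on a fresh batch, and let $\Pi_{j+1}$ be its spectral projector for the eigenvalues larger than $b_j$.

The summands of $\widehat\Sigma_j$ have norm at most $BKd\leq n^{1/2+\gamma-\delta}$. By (F2), we may therefore assume that $\|\widehat\Sigma_j-\Sigma_j\|\leq1$ for all $j$. We claim that $r_{j+1}\leq r_j/B$. For $j=0$, this follows from $\tr\,\widehat\Sigma_0\leq Br_0$. For $j\geq1$, we have $\Sigma_j\preceq\Sigma_{j-1}$, so $\widehat\Sigma_j\preceq\widehat\Sigma_{j-1}+2I$. Consequently,
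\[
\widehat\Sigma_j\preceq2\Pi_j\widehat\Sigma_j\Pi_j+2(I-\Pi_j)\widehat\Sigma_j(I-\Pi_j)\preceq2\Pi_j\widehat\Sigma_j\Pi_j+4b_{j-1}I .
\]
So $r_{j+1}$ is at most the number of eigenvalues of $\Pi_j\widehat\Sigma_j\Pi_j$ larger than $b_{j-1}\geq B^2$. This matrix has trace at most $Br_j$, which proves the claim. It follows that $r_{J+1}=0$, and hence $\|\Sigma_J\|\leq CB^2$.

\medskip\noindent\emph{The spectral step.}
Write $\omega=\omega_J$ and $\tilde\nu_c=\E[\omega(\psi)\psi\mid c]$. By conditional independence,
\[
M:=\E[\omega(\psi)\omega(\psi')\,\psi\psi'^T]=\sum_cw_c\tilde\nu_c\tilde\nu_c^T .
\]
This matrix is positive semidefinite with rank at most $K$, whatever the filter does to the distant components. Let $\widehat M$ be its empirical version on a fresh batch. We apply (F2) with $b=BKd$ and $v=BKd\|\Sigma_J\|\leq CB^3Kd$. Since $Kd/n\leq\xi^2$, it gives $\|\widehat M-M\|\leq n^{2\gamma}\xi$.

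Let the rows of $Q_t$ be the $K\wedge(k_{t-1}d)$ leading left singular vectors of $\widehat M$, and set $\Pi^\perp=I-Q_t^TQ_t$. Since $M$ has rank at most $K$, we have $\|\Pi^\perp\widehat M\|\leq\|\widehat M-M\|$. Therefore
\[
w_c\|\Pi^\perp\tilde\nu_c\|^2\leq\|\Pi^\perp M\Pi^\perp\|\leq2n^{2\gamma}\xi .
\]
If $c$ is near, then \eqref{eq:tail} and the Cauchy--Schwarz inequality give $\|\nu_c-\tilde\nu_c\|^2\leq2^TKd(J+1)n^{-10}\leq n^{-8}$. Hence $\|\Pi^\perp\nu_c\|^2\leq5n^{2\gamma}\xi/w_c$. Finally,
\[
\dist(x_c^{\otimes t},W_t)^2=\|x_c\|^{2t}-\|Q_t\nu_c\|^2=\|x_c\|^2\,\dist(x_c^{\otimes(t-1)},W_{t-1})^2+\|\Pi^\perp\nu_c\|^2 .
\]
The lemma follows by induction, as $5T\leq n^\gamma$. We have used $T(J+2)$ batches, and (F2) once for each of them.
\end{proof}

\subsection{From a subspace to a list of candidates}

The next lemma uses no observations.

\begin{lem}\label{lem:list}
For every constant $\eta\in(0,1)$, there are constants $\kappa\in(0,\kappa_0]$ and $C_\eta$ such that the following holds for $n$ large enough. Given a tower of height $T=\lfloor\kappa\log n\rfloor$, one can compute in polynomial time a random list of at most $n^{C_\eta}$ points of $\R^d$. Every fixed $x$ with $\|x\|\leq1$ and $\dist(x^{\otimes T},W_T)^2\leq n^{-\gamma}$ is within $\eta$ of this list, with probability at least $1-n^{-5}$.
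\end{lem}

\begin{proof}
Choose $\kappa\leq\kappa_0$ with $\kappa\log(16/\eta^2)\leq\gamma/2$, and then $\Lambda\geq1$ with $(\Lambda\eta)^2\geq20e^{4/\kappa}$.

A \emph{run} draws vectors $v_1,\ldots,v_T$ one after the other. Let $\Psi_j$ be the squared Frobenius norm of the linear map $U_T(v_1\otimes\cdots\otimes v_j\otimes\,\cdot\,)$, so that $\Psi_0\leq K$. Given $v_1,\ldots,v_{j-1}$, we can write
\[
\Psi_j=\Psi_{j-1}\,v_j^TS_jv_j,\qquad S_j\succeq0,\quad\tr\,S_j\leq1,
\]
with $S_j=0$ if $\Psi_{j-1}=0$. Let $E_j$ be the span of the eigenvectors of $S_j$ whose eigenvalue exceeds $\Lambda^{-2}$. Its dimension is at most $\Lambda^2$. We draw $v_j$ from the standard Gaussian law on $E_j^\perp$.

A run takes polynomial time. Indeed, $\Psi_j=\beta_j^TG_j\beta_j$, where $\beta_0=1$, $\beta_j=Q_j(\beta_{j-1}\otimes v_j)$, $G_T=I$, and $G_{j-1}$ is the partial trace of $Q_j^TG_jQ_j$ over $\R^d$.

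Say that the run \emph{succeeds} if $\dist(x,E_j)\leq\eta/2$ for some $j$. To bound its probability of success, we change the law of the run. Let $x_j$ be the projection of $x$ on $E_j^\perp$. Whenever $x_j\neq0$, set $e_j=x_j/\|x_j\|$ and condition the draw of $v_j$ on $\langle v_j,e_j\rangle\in[\Lambda,2\Lambda]$. This event has a constant probability $\pi>0$. The resulting law $\widetilde\P$ has density at most $\pi^{-T}$ with respect to the original one.

Under $\widetilde\P$, and given the past, the second moment matrix of $v_j$ is at most $4\Lambda^2e_je_j^T+(I-e_je_j^T)$, where we put $e_j=0$ if $x_j=0$. Since $e_j^TS_je_j\leq\Lambda^{-2}$, the conditional mean of $v_j^TS_jv_j$ is at most $5$. Hence $\widetilde\E\Psi_T\leq K5^T$.

Write $x^{\otimes T}=U_T^T\theta+r$, with $\|\theta\|\leq1$ and $\|r\|^2\leq n^{-\gamma}$. Contracting a tensor with $v_j$ multiplies its squared norm by at most $4\Lambda^2$ in conditional mean. Therefore
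\[
\widetilde\E\prod_{j=1}^T\langle x,v_j\rangle^2\leq2\,\widetilde\E\Psi_T+2\,\widetilde\E\langle r,v_1\otimes\cdots\otimes v_T\rangle^2\leq2K5^T+2(4\Lambda^2)^Tn^{-\gamma}.
\]
If the run fails, then $\langle x,v_j\rangle=\|x_j\|\langle e_j,v_j\rangle\geq\Lambda\eta/2$ for all $j$. By Markov's inequality,
\[
\widetilde\P(\text{failure})\leq2K\Big(\frac{20}{\Lambda^2\eta^2}\Big)^T+2n^{-\gamma}\Big(\frac{16}{\eta^2}\Big)^T\leq\frac{2K}{n^2}+2n^{-\gamma/2}\leq\frac12 .
\]
Under the original law, a run thus succeeds with probability at least $\pi^T/2\geq n^{-C}$. We perform $n^{C+1}$ independent runs, and output an $\eta/2$-net of the unit ball of each subspace $E_j$ encountered. Each net has at most $(5/\eta)^{\Lambda^2}$ points.
\end{proof}

\subsection{Locating the heavy centers}

\begin{lem}\label{lem:nearest}
Let $\cL$ be a fixed non-empty set of at most $n^b$ points of a Euclidean space, let $Y\sim\mathcal N(\mu,I)$, and let $\hat a$ be a point of $\cL$ nearest to $Y$. With probability at least $1-n^{-5}$,
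\[
\|\hat a-\mu\|\leq\dist(\mu,\cL)+2\sqrt{2(b+5)\log n}.
\]
\end{lem}
\begin{proof}
Let $a^*\in\cL$ be nearest to $\mu$, and let $s=\sqrt{2(b+5)\log n}$. With the stated probability, $\langle Y-\mu,a-a^*\rangle\leq s\|a-a^*\|$ for all $a\in\cL$. Then
\[
\|\hat a-\mu\|^2-\|a^*-\mu\|^2\leq2\langle Y-\mu,\hat a-a^*\rangle\leq2s\big(\|\hat a-\mu\|+\|a^*-\mu\|\big).\qedhere
\]
\end{proof}

An \emph{$R$-cover} is a set that contains a point within distance $R$ of every heavy center. Set $C_*=32(C_{1/4}+6)$ and $R_*=\sqrt{C_*\log n}$.

\begin{prop}\label{prop:cover}
For every constant $\eta\in(0,1)$, one can compute from $O(\log^2n)$ batches, in polynomial time, a set of at most $n^{C_\eta+1}$ points that is an $\eta R_*$-cover with probability at least $1-n^{-3}$.
\end{prop}
\begin{proof}
We first describe a refinement step. Suppose that we have an $R$-cover with at most $n$ points, where $R\geq R_*$. For each of its points $a$, build the tower of Lemma~\ref{lem:tower}, using the same batches for all $a$. Apply Lemma~\ref{lem:list} to it, and map the list by $x\mapsto a+Rx$. The union of these lists has at most $n^{C_\eta+1}$ points. For a heavy $c$, we have $n^{3\gamma}\xi/w_c\leq n^{-\gamma}$, and we only need the two lemmas to succeed at one anchor within $R$ of $\mu_c$. So the union is an $\eta R$-cover with probability at least $1-2Kn^{-5}$.

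If $R\geq2R_*$, we refine with $\eta=1/4$, and then keep only the nearest neighbours of the points of a fresh batch. At most $n$ points remain. By Lemma~\ref{lem:nearest}, applied to one point of each heavy component, they form a cover of radius $R/4+R_*/2\leq R/2$.

We start from the points of one batch, which form an $n$-cover with probability at least $1-n^{-5}$, and from $R=2^{\lceil\log_2n\rceil}R_*$. After $\lceil\log_2n\rceil$ rounds, we have an $R_*$-cover with at most $n$ points. A last refinement, with the required $\eta$, gives the result. The total probability of failure is $O(Kn^{-5}\log n)$.
\end{proof}

\subsection{A dictionary that approximates the mixture}

Fix $\kappa\in(0,\kappa_0]$, and then $\eta\in(0,1)$, such that
\[
\kappa\log(eC_*/\kappa)\leq\gamma,\qquad e\eta^2C_*/\kappa\leq e^{-1/\kappa}.
\]
Let $T=\lfloor\kappa\log n\rfloor$. The Chernoff bounds for the Poisson distribution give
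\begin{equation}\label{eq:poisson}
\sum_{t\leq T}\frac{R_*^{2t}}{t!}\leq\Big(\frac{eC_*}{\kappa}\Big)^{\kappa\log n}\leq n^\gamma,\qquad
\P\big(\mathrm{Poi}(\eta^2R_*^2)>T\big)\leq\Big(\frac{e\eta^2C_*}{\kappa}\Big)^{\kappa\log n}\leq\frac1n .
\end{equation}
Let $\cL$ be the set given by Proposition~\ref{prop:cover} for this $\eta$. For each $a\in\cL$, we build a tower $(U^a_t)_{t\leq T}$ with anchor $a$ and radius $R_*$, on common fresh batches. With probability at least $1-2n^{-3}$, every heavy center is within $\eta R_*$ of an anchor at which Lemma~\ref{lem:tower} succeeds. We work on this event.

We append to each remaining observation $y$ an independent vector $z\sim\mathcal N(0,I_d)$. The pair has density
\[
F(y,z)=\sum_cw_c\phi_{\mu_c}(y,z),\qquad\text{where}\quad\phi_a(y,z)=\phi(y-a)\phi(z).
\]
For $a\in\cL$, set $\zeta_a=(y-a+iz)/\sqrt2\in\mathbb C^d$ and
\[
\Phi_a(y,z)=\Big(U^a_t\zeta_a^{\otimes t}/\sqrt{t!}\Big)_{0\leq t\leq T}.
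\]
This vector has at most $1+KT$ coordinates, and it can be evaluated in polynomial time. Under $\phi_a$, the vector $\zeta_a$ is standard complex Gaussian, so its monomials $\zeta_a^\beta/\sqrt{\beta!}$ are orthonormal. Equivalently, for real tensors $A_t$ of order $t$, with symmetrizations $\mathrm{Sym}A_t$,
\begin{equation}\label{eq:fock}
\int\Big|\sum_t\frac{\langle A_t,\zeta_a^{\otimes t}\rangle}{\sqrt{t!}}\Big|^2\phi_a=\sum_t\|\mathrm{Sym}A_t\|^2\leq\sum_t\|A_t\|^2 .
\end{equation}

Let $\Gamma=|\cL|(1+KT)$ and $g_0=\Gamma^{-1}\sum_{a\in\cL}\|\Phi_a\|^2\phi_a$, which is a positive function. An \emph{atom} is a function
\[
\frac1n\,g_0+\Big(1-\frac1n\Big)\big(\Phi_a^*S\Phi_a\big)\,\phi_a,
\]
where $a\in\cL$ and $S$ is real symmetric with $S\succeq0$ and $\tr\,S\leq1$. By \eqref{eq:fock}, every convex combination $g$ of atoms satisfies
\begin{equation}\label{eq:sandwich}
\int g\leq1,\qquad g_0/n\leq g\leq\Gamma g_0 .
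\end{equation}

\begin{lem}\label{lem:approx}
Let $\eps_0=3Kn^{4\gamma}\xi$. There are atoms $g_1,\ldots,g_K$ such that $g^*=\sum_cw_cg_c$ satisfies $h^2(F,g^*)\leq2\eps_0$ and $\int g^*\geq1-2\eps_0$.
\end{lem}
\begin{proof}
Let $c$ be heavy, let $a$ be its anchor, and set $b=\mu_c-a$. The function
\[
H=\exp\Big(\frac{\langle b,\zeta_a\rangle}{\sqrt2}-\frac{\|b\|^2}4\Big)=\sum_{t\geq0}\frac{\langle A_t,\zeta_a^{\otimes t}\rangle}{\sqrt{t!}},\qquad A_t=e^{-\|b\|^2/4}\,\frac{(b/\sqrt2)^{\otimes t}}{\sqrt{t!}},
\]
satisfies $|H|^2\phi_a=\phi_{\mu_c}$. The numbers $\|A_t\|^2$ are the Poisson probabilities with mean $\|b\|^2/2\leq\eta^2R_*^2$. Let $\theta=(U^a_tA_t)_{t\leq T}$. By Lemma~\ref{lem:tower} and \eqref{eq:poisson},
\[
0\leq1-\|\theta\|^2=\sum_{t\leq T}\dist(A_t,W_t)^2+\sum_{t>T}\|A_t\|^2\leq\frac{n^{4\gamma}\xi}{w_c}+\frac1n\leq\frac{2n^{4\gamma}\xi}{w_c}.
\]
The tensors $A_t$ are symmetric, so polarizing \eqref{eq:fock} gives $\int(\theta^T\Phi_a)\overline H\phi_a=\|\theta\|^2$. The atom $g_c$ with parameters $a$ and $S=\theta\theta^T$ therefore satisfies $\int\sqrt{g_c\phi_{\mu_c}}\geq(1-1/n)\|\theta\|^2$.

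For the other components, whose weights are less than $n^{4\gamma}\xi$, take any atom. By the Cauchy--Schwarz inequality,
\[
\int\sqrt{Fg^*}\geq\sum_cw_c\int\sqrt{g_c\phi_{\mu_c}}\geq1-\frac1n-2Kn^{4\gamma}\xi\geq1-\eps_0 .
\]
Since $\int g^*\leq1$, this gives $h^2(F,g^*)\leq2\eps_0$. It also gives $\int g^*\geq(1-\eps_0)^2\geq 1-2\eps_0$.
\end{proof}

\subsection{Fitting the dictionary}

\begin{lem}\label{lem:fit}
From one fresh batch, one can compute in polynomial time a convex combination $\hat g$ of atoms such that $h^2(F,\hat g)\leq C\eps_0\log^2n$ with probability at least $1-n^{-2}$.
\end{lem}

\begin{proof}
Let $P_N$ be the empirical mean over the batch, and let $L=\log(n\Gamma)=O(\log n)$. By \eqref{eq:sandwich}, the logarithms of two convex combinations of atoms differ by at most $L$.

\medskip\noindent\emph{Optimization.}
Start from any atom $g$, and repeat the following step $M=\lceil1/\xi\rceil$ times. Maximize $P_N\log((1-s)g+sg')$ over $s\in[0,1]$ and over the atoms $g'$, up to an error $n^{-4}$, and update $g$ if this increases $P_N\log g$. For each anchor, the objective is a concave function of $(s,sS)$ on a convex set, with a polynomial Lipschitz constant. So a step takes polynomial time. Let $\hat g$ be the final value of $g$.

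Let $G=P_N\log(g^*/g)$ be the current gap. Suppose that $G>0$, and put $\alpha=G/L\leq1$. Consider the $K$ admissible updates $g^{(c)}=(g+\alpha w_cg_c)/(1+\alpha w_c)$. The function $x\mapsto\log(1+x)$ is subadditive on $\R_+$ and the logarithm is concave, so
\begin{align*}
\sum_cP_N\log\frac{g^{(c)}}g&\geq P_N\log\Big(1+\frac{\alpha g^*}g\Big)-\alpha\\
&\geq\log(1+\alpha)+\frac{\alpha G}{1+\alpha}-\alpha\ \geq\ \frac{\alpha G-\alpha^2}2\ \geq\ \frac{G^2}{4L}.
\end{align*}
As long as $G\geq1/n$, a step therefore decreases $G$ by at least $G^2/(8LK)$. If the gap remains positive, $1/G$ increases by at least $1/(8LK)$. After $M$ steps,
\begin{equation}\label{eq:gap}
P_N\log(\hat g/g^*)\geq-8LK\xi .
\end{equation}

\noindent\emph{Estimation.}
Fix a convex combination $g$ of atoms, and write $\ell=\log(g/g^*)$ and $h=h(g,g^*)$. From $\ell\leq2(e^{\ell/2}-1)$, $|\ell|\leq(L+2)|e^{\ell/2}-1|$ and Lemma~\ref{lem:approx}, we get
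\[
\int g^*\ell\leq\int g-\int g^*-h^2\leq2\eps_0-h^2,\qquad\int g^*\ell^2\leq(L+2)^2h^2 .
\]
Now write $F=g^*+(\sqrt F-\sqrt{g^*})^2+2\sqrt{g^*}(\sqrt F-\sqrt{g^*})$. Since $h^2(F,g^*)\leq2\eps_0$,
\[
\int F\ell\leq-h^2+2(L+1)\eps_0+2(L+2)h\sqrt{2\eps_0},\qquad\int F\ell^2\leq2(L+2)^2h^2+4L^2\eps_0 .
\]
By Bernstein's inequality, with probability at least $1-e^{-s}$,
\begin{equation}\label{eq:bernstein}
P_N\ell\leq-h^2/2+CL^2(\eps_0+s/N).
\end{equation}

The output $\hat g$ is a convex combination of $M+1$ atoms. We discretize the matrices $S$ in Frobenius norm, and the vector of weights in $\ell^1$ norm, at precision $1/(2\Gamma n^2)$. By \eqref{eq:sandwich}, this changes $\log g$ by at most $1/n$, uniformly. The logarithm of the number of discretized combinations is at most $CMK^2\log^3n$. A union bound shows that, with probability at least $1-n^{-2}$, inequality \eqref{eq:bernstein} holds for all of them with $s=CMK^2\log^3n$. Since $n\xi^2\geq K$,
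\[
\frac sN\leq\frac{CK^2\log^6n}{n\xi}\leq CK\xi\log^6n\leq\eps_0 .
\]
We apply \eqref{eq:bernstein} to the discretization of $\hat g$ and use \eqref{eq:gap}. This gives $h^2(\hat g,g^*)\leq CL^2\eps_0$, and the triangle inequality concludes the proof.
\end{proof}

\subsection{Conclusion}\label{sec:end}

Draw $z_0\sim\mathcal N(0,I_d)$. For $y\in\R^p$, set
\[
\hat f(y)=\frac{\hat g(Py,z_0)}{\phi(z_0)}\ \phi^\perp(y-Py),
\]
where $\phi^\perp$ is the standard Gaussian density on the kernel of $P$. Let $f_P$ be the mixture on $\R^p$ with the projected centers. Integrating over $z_0$ gives
\[
\E_{z_0}h^2(f_P,\hat f)=h^2(F,\hat g).
\]
All the events used above hold together with probability at least $1-1/n$. On their intersection, Section~\ref{sec:pca} and Lemma~\ref{lem:fit} give
\[
\E_{z_0}h^2(f,\hat f)\leq2h^2(f,f_P)+2h^2(F,\hat g)\leq CKn^{4\gamma}\xi\log^2n\leq Cn^\delta K\xi .
\]
Outside it, $\E_{z_0}h^2(f,\hat f)\leq1+\int\hat g\leq2$. Since $1/n\leq\xi$, this proves Theorem~\ref{thm:upper}.

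\section{Proof of Corollary~\ref{cor:clustering}}

The assumption on the weights implies $n^\delta K\xi\leq1$. Split the sample into two halves. On each half, run Section~\ref{sec:pca} and Proposition~\ref{prop:cover} with $\eta=1/2$, and with $\delta/2$ in place of $\delta$. All the components are heavy. By \eqref{eq:pca}, each half yields a list of polynomial size in $\R^p$ that contains a point within $R_*+1$ of every center.

Replace each observation by its nearest neighbour in the list computed from the other half. By Lemma~\ref{lem:nearest} and a union bound, with probability at least $1-n^{-2}$, each of the $n$ resulting points is within $r=C\sqrt{\log n}$ of its own center. Put two observations in the same group when these points are at distance at most $2r$. This recovers the partition as soon as $\sqrt2\,\Delta>4r$.

\end{document}
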